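\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}{{\dot H^{1/2}}}
\newcommand{\ei}{e^{it\Delta}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\title{Global existence and scattering for the cubic, defocusing NLS in 3 dimensions with data in a critical Besov space\footnote{MSC 35Q55}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
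There is $q>0$ such that the defocusing cubic NLS on $\R^3$ has a global solution for every datum in the scale invariant space $\dot B^{1/2}_{2,q}$. The solution scatters if its mass is finite. More generally, it suffices that a datum in $\hd$ gain a fixed power of the logarithm along one sequence of frequencies. We assume no symmetry and no a priori bound.
\end{abstract}

\section{Introduction}

This paper concerns large solutions of
\begin{equation}\label{cp}
i\partial_tu+\Delta u=|u|^2u,\qquad u(0)=u_0\in\hd(\R^3).
\end{equation}
Kenig and Merle \cite{KM} proved that a solution which stays bounded in $\hd$ is global and scatters, and asked whether such a bound always holds. We remove their hypothesis for a scale invariant class of data. For dyadic $N$ put
\[
\kappa_N(f)=N^{-1/2}\big\|\min(|\xi|,N)\hat f\,\big\|_{L^2},
\qquad\text{so that}\qquad \sum_N\kappa_N(f)^2\simeq\|f\|_\hd^2 .
\]

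\begin{thm}\label{main}
There is an absolute constant $b\ge1$ with the following property. Let $u_0\in\hd(\R^3)$ satisfy
\begin{equation}\label{hyp}
\liminf_{N\to\infty}\,(\log N)^b\kappa_N(u_0)=0 .
\end{equation}
Then the solution $u$ of \eqref{cp} is global. If also $u_0\in L^2$, then $\sup_{t\in\R}\|u(t)\|_\hd<\infty$, and there are $u_\pm\in\hd$ with
\[
\lim_{t\to\pm\infty}\|u(t)-\ei u_\pm\|_\hd=0 .
\]
\end{thm}

Condition \eqref{hyp} holds for all $u_0\in\dot B^{1/2}_{2,q}$ when $q\le1/b$, and for all $u_0\in H^s$ when $s>1/2$. It also allows data whose $\hd$ tails decay arbitrarily slowly (see Section 5). The theorem does not settle the question of \cite{KM} for arbitrary nonradial data in $\hd$: our $b$ is very large, and we prove scattering only for finite mass.

After rescaling, the frequencies below some $L$ have bounded energy. We must follow them for a time $K$, and $L$ is only a power of $\log K$. The difficulty is to bound the high frequency waves that the low frequencies emit during this time. Gaining a power of $L$ at each dyadic step gives $\exp(-c\log^2L)$, while we need $\exp(-L^\beta)$. In Section 4 we show that emitted waves spread out, and remain spread out after further interaction with the solution. Such waves interact weakly, so that the smallness is squared each time the frequency is multiplied by a fixed constant. The linear theory needed for this is a bilinear estimate on the whole time interval (Lemma \ref{bil}) and a weighted version of it (Lemma \ref{wt}).

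We finish with the earlier work. Below the energy space, Bourgain \cite{B} obtained global solutions in $H^s$ for $s>11/13$. Scattering was proved for $s>4/5$ in \cite{CKSTT}, for $s>5/7$ in \cite{D1}, for $s>49/74$ in \cite{Su}, and for radial data with $s>1/2$ in \cite{D2}. The two results closest to ours are recent. Su and Zhao \cite{SZ} treated all data in $H^s$, $s>1/2$. Chen, Shen, Su, Wu and Zhao \cite{CSSWZ} treated all radial data in $\hd$. The nonradial results at critical regularity in \cite{B}, \cite{D3}, \cite{SW} require spatial decay, whereas \eqref{hyp} involves only $|\hat u_0|$.

We borrow several ideas. Recurrences in frequency on long time intervals are used in \cite{D2} and \cite{SZ}. Lemma \ref{tr} is a version of the directional identity of \cite{SZ}, which is related to those of Planchon and Vega \cite{PV}. In \cite{CSSWZ}, fast decay in frequency pays for a long time interval, with a cutoff that is logarithmic in its length. There the decay comes from the radial geometry. The last step of Section 5 is the usual splitting into distant and recent past, as in \cite{DM}.

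\section{The Cauchy problem and linear estimates}

Write $F(z)=|z|^2z$, $F'(z)h=2|z|^2h+z^2\bar h$, $\|\cdot\|_p=\|\cdot\|_{L^p(\R^3)}$ and $L^qL^r=L^q_tL^r_x$. Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For dyadic $N$ let $P_{\le N}=\chi(D/N)$, $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. We write $f_N=P_Nf$, and similarly $f_{\le N}$, $f_{>N}$. Fourier supports always refer to the space variable. A pair $(q,r)$ is admissible if $2/q+3/r=3/2$ and $2\le q\le\infty$.

\begin{lem}[Linear estimates, \cite{KT}, \cite{KPV}]\label{lin}
Let $(q,r)$, $(\tilde q,\tilde r)$ be admissible, and let $\cD G(t)=\int_{t_1}^te^{i(t-s)\Delta}G(s)\,ds$. Then
\begin{itemize}
\item[i)] $\|\ei f\|_{L^qL^r}\lesssim\|f\|_2$ and $\|\cD G\|_{L^qL^r}\lesssim\|G\|_{L^{\tilde q'}L^{\tilde r'}}$;
\item[ii)] $\|\ei f\|_\infty\lesssim|t|^{-3/2}\|f\|_1$ and $\|\cD G\|_{L^8L^4}\lesssim\|G\|_{L^{8/3}L^{4/3}}$;
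\item[iii)] $\|\ei P_Nf\|_{L^2(\R\times Q)}^2\lesssim(N\mu)^{-1}\|f\|_2^2$ for every cube $Q$ of side $1/\mu$.
\end{itemize}
\end{lem}

The second bound in ii) follows from the $L^{4/3}\to L^4$ decay and the Hardy--Littlewood--Sobolev inequality.

By \cite{CW}, \cite{KM}, problem \eqref{cp} has a unique maximal solution, continuous in $\hd$, with forward lifespan $[0,T_+)$. On compact subintervals it depends continuously on $u_0$, and $|\nabla|^{1/2}u\in L^qL^r$ for all admissible pairs. The mass is conserved if it is finite.

\begin{thm}[\cite{KM}]\label{km}
If $\sup_{0\le t<T_+}\|u(t)\|_\hd<\infty$, then $T_+=\infty$.
\end{thm}

\begin{lem}[Interaction Morawetz estimate, \cite{CKSTT}]\label{mor}
If $u_0\in H^{1/2}$ and $T<T_+$, then
$\|u\|^4_{L^4([0,T]\times\R^3)}\lesssim\|u_0\|_2^2\sup_{[0,T]}\|u(t)\|^2_\hd$.
\end{lem}

This is proved in \cite{CKSTT} for smooth solutions, and extends by continuous dependence and Fatou's lemma.

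\begin{lem}\label{crit}
There is an absolute $\delta_0>0$ such that, if $T_+=\infty$ and
$\|e^{i(t-t_0)\Delta}u(t_0)\|_{L^8([t_0,\infty);L^4)}\le\delta_0$ for some $t_0$, then $u$ is bounded in $\hd$ on $[0,\infty)$ and scatters at $+\infty$.
\end{lem}

\begin{proof}
Lemma \ref{lin} ii) and continuity give $\|u\|_{L^8([t_0,\infty);L^4)}\le2\delta_0$. By the fractional product rule,
\[
\||\nabla|^{1/2}F(u)\|_{L^{8/5}L^{4/3}}\lesssim\|u\|_{L^8L^4}^2\||\nabla|^{1/2}u\|_{L^{8/3}L^4}.
\]
Lemma \ref{lin} i) now bounds $|\nabla|^{1/2}u$ in every admissible norm on $[t_0,\infty)$, and shows that $e^{-it\Delta}u(t)$ converges in $\hd$.
\end{proof}

We shall use the atomic space of Koch and Tataru \cite{KoT}.

\begin{dfn}
Let $I=[t_1,t_0]$. An atom is a function $\sum_j1_{I_j}(t)\ei f_j$, with finitely many disjoint intervals $I_j\subset I$ and $\sum\|f_j\|_2^2\le1$. We let $\|z\|_U=\|z\|_{U(I)}$ be the infimum of $\sum|c_n|$ over the representations $z=\sum c_n\phi_n$ by atoms, and we set
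\[
\|G\|_*=\sup_{\phi\text{ an atom}}\Big|\int_I\langle G,\phi\rangle\,dt\Big| .
\]
We call $e^{-it\Delta}z(t)$ the profile of $z$.
\end{dfn}

A bounded operator on $L^2$, applied to the profile, acts on $U$ with no larger norm. Estimates in $L^2_t$ for free solutions pass to atoms, and hence to $U$. In particular $\sup_t\|z(t)\|_2+\|z\|_{L^2L^6}\lesssim\|z\|_U$ and $\|G\|_*\lesssim\|G\|_{L^2L^{6/5}}$.

\begin{lem}\label{duh}
We have $\|\cD G\|_U\lesssim|I|\,\|G\|_{L^\infty L^2}$. If $2$, $|I|$ and $\|G\|_{L^\infty L^2}$ are all at most $B$, then also
\[
\|\cD G\|_U\lesssim(\log B)\|G\|_*+B^{-10}.
\]
\end{lem}

\begin{proof}
Let $f$ be the profile of $\cD G$. Divide $I$ into $2^m$ equal intervals, and let $f_m$ be constant on each one and equal to $f$ at its left endpoint. Then $f_0=0$ and $f_m\to f$ uniformly. The nonzero values of the step function $f_m-f_{m-1}$ are integrals of $e^{-is\Delta}G(s)$ over disjoint intervals of length $2^{-m}|I|$. Hence
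\[
\|\ei(f_m-f_{m-1})\|_U\le\min\big(\|G\|_*,\ 2^{-m/2}|I|\,\|G\|_{L^\infty L^2}\big),
\]
and we sum over $m$.
\end{proof}

\section{The long time estimate}

Theorem \ref{main} will follow by scaling from the next proposition.

\begin{pp}\label{long}
There are absolute constants $\beta,\epsilon_1>0$ such that the following holds for all large dyadic $L$. Let $K=\exp(L^\beta)$, and let $u_0\in\hd$ satisfy
\begin{equation}\label{data}
\kappa_L(u_0)\le L^{-5/2},\qquad\|P_{\le L}u_0\|_4\le\tfrac1{10},\qquad\|P_{>L/2}u_0\|_\hd\le\epsilon_1 .
\end{equation}
Then $T_+>K$, and on $[0,K]$ we have
\begin{equation}\label{concl}
\|\nabla u_{\le L}\|_{L^\infty L^2}+\|u_{\le L}\|_{L^\infty L^4}+\|u_{>L}\|_{L^\infty\hd}+\|u_{>L}\|_{L^8L^4}\lesssim1 .
\end{equation}
\end{pp}

The proof is a continuity argument. Throughout Sections 3 and 4 we write
\[
v=u_{\le L},\qquad a=u_{\le1},
\]
and we assume that $T_0\le K$, $T_0<T_+$, and that on $[0,T_0]$
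\begin{equation}\label{boot}
\|\nabla v(t)\|_2+\|v(t)\|_4\le1,\qquad\|u_{>L}(t)\|_\hd\le\epsilon,\qquad\|u_{>L/64}\|_{L^2L^6}\le L^{-1}.
\end{equation}
Here $\epsilon\le1$ is a small constant, and implicit constants do not depend on it. We take $\beta\le1/300$, and $L$ is chosen large after all the other constants. By \eqref{boot} and Sobolev's inequality, for $1\le M\le L$,
\begin{equation}\label{basic}
\begin{gathered}
\|\nabla u_{\le M}\|_2+\|u_{\le M}\|_4+\|u_{\le M}\|_6+\|u_{>M}\|_2+\|u_{>M}\|_3\lesssim1,\\
\|F(a)\|_{4/3}+\|F(u)-F(a)\|_1\lesssim1 .
\end{gathered}
\end{equation}
The key point is the following bound, which does not grow with the time interval. It is proved in Section 4.

\begin{pp}\label{key}
Let $A=10^5$. If $\beta$ is a small enough absolute constant, then \eqref{boot} implies
\[
\|u_N\|_{U([0,T_0])}\le L^A\qquad\text{for }2L^{19/20}\le N\le L/2 .
\]
\end{pp}

Both propositions use the next two lemmas. For $g=u_{\le M}$ put
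\[
\cR_M=P_{\le M}F(u)-F(g),\qquad e=\tfrac12|\nabla g|^2+\tfrac14|g|^4 .
\]
Then $ig_t+\Delta g=F(g)+\cR_M$, and therefore
\begin{equation}\label{en}
\partial_te=\nabla\cdot\re(\bar g_t\nabla g)-\re(\bar g_t\cR_M).
\end{equation}

\begin{lem}\label{err}
Let $2^{10}\le M\le L$ and $h=u_{>M/64}$. At each time, $\|\cR_M\|_{6/5}\lesssim\|h\|_6$. If $|\Psi|\lesssim1$ and $\Psi$ has Fourier support in $|\xi|\le2$, then
\[
\Big|\int\Psi\,\overline{\partial g}\,\cR_M\,dx\Big|\lesssim M^2\|h\|_6^2\qquad\text{for }\partial=\partial_t,\ \partial_{x_j}.
\]
\end{lem}

\begin{proof}
Let $g_0=u-h$ and $P=P_{\le M}$, so that $g=g_0+Ph$. Expand
\[
F(g_0+h)=F(g_0)+F'(g_0)h+Q(h),\qquad|Q(h)|\lesssim|g_0||h|^2+|h|^3 .
\]
Since $PF(g_0)=F(g_0)$, we have $\cR_M=\cR'+\cR''$, where
\[
\cR'=P(F'(g_0)h)-F'(g_0)Ph,\qquad\cR''=PQ(h)-Q(Ph).
\]
The gradients of $g_0^2$ and $|g_0|^2$ are bounded in $L^{3/2}$. Writing the commutator with the kernel of $P$ gives $\|\cR'\|_{6/5}\lesssim\|h\|_6$. By \eqref{basic}, $\|\cR''\|_{6/5}\lesssim\|h\|_6$ and $\|\cR''\|_{L^2+L^{3/2}}\lesssim\|h\|_6^2$. The equation, \eqref{basic} and Bernstein's inequality give $\|\partial g\|_2+\|\partial g\|_3\lesssim M^2$. This settles the contribution of $\cR''$.

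The Fourier support of $\cR'$ lies in $|\xi|\ge7M/8$, so in its contribution we may replace $\partial g$ by $P_{>M/4}\partial g$. Now $P_{>M/4}$ annihilates $g_0$ and $F(g_0)$, and $\|F(u)-F(g_0)\|_{L^2+L^{6/5}}\lesssim\|h\|_6$. The equation and Bernstein's inequality yield $\|P_{>M/4}\partial g\|_6\lesssim M^2\|h\|_6$, which finishes the proof.
\end{proof}

Let $\nu$ be the dyadic number in $(L^{1/2}/2,L^{1/2}]$.

\begin{lem}\label{bil}
If $M\le\nu$ and $N\ge L^{4/5}$, then
\begin{equation}\label{bil1}
\|u_{\le M}\,\ei P_Nf\|_{L^2([0,T_0]\times\R^3)}\lesssim N^{-1/3}\|f\|_2 .
\end{equation}
If $I\subset[0,T_0]$ and $z\in U(I)$ has Fourier support in $|\xi|\ge2L^{4/5}$, then for every dyadic $M$
\begin{equation}\label{bil2}
\|v_{\le M}\,z\|_{L^2L^2}\lesssim L^{-1/4}\|z\|_U .
\end{equation}
\end{lem}

\begin{proof}
Fix a dyadic $\mu\le\nu$. Cut $[0,T_0]$ into consecutive intervals $I_j$ of length $\mu^{-2}$, the last one possibly shorter, and tile $\R^3$ by cubes $Q$ of side $1/\mu$. We have $\|u_\mu\|_2\lesssim\mu^{-1}$, and by \eqref{basic}
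\[
\int|u_\mu||\partial_tu_\mu|\,dx\lesssim\|u_\mu\|_2\|\Delta u_\mu\|_2+\|u_\mu\|_4+\|u_\mu\|_\infty\lesssim\langle\mu\rangle^{1/2}.
\]
Hence $\|\sup_{t\in I_j}|u_\mu|^2\|_1\lesssim\mu^{-2}\langle\mu\rangle^{1/2}$. Since $u_\mu$ is reproduced by convolution with a Schwartz kernel at scale $1/\mu$, it follows that
\begin{equation}\label{slot}
\sum_Q\,\sup_{I_j\times Q}|u_\mu|^2\lesssim\mu\langle\mu\rangle^{1/2}.
\end{equation}

Choose any cubes $Q_j$, and let $T_jf=1_{I_j\times Q_j}\ei P_Nf$. By Lemma \ref{lin} iii), $\|T_j\|^2\lesssim(N\mu)^{-1}$. If $p(|\xi|)$ is the symbol of $P_N$, the kernel of $T_jT_k^*$ is a restriction of $\mathcal K(t-t',x-x')$, where
\[
\mathcal K(t,x)=c\int e^{ix\cdot\xi-it|\xi|^2}p(|\xi|)^2d\xi=c'\int_0^\infty e^{-it\omega}p(\sqrt\omega)^2\,\frac{\sin(\sqrt\omega|x|)}{|x|}\,d\omega .
\]
Let $d=\operatorname{dist}(I_j,I_k)\ge\mu^{-2}$. For fixed $x$, consider convolution with $\mathcal K(\cdot,x)$ as a map from $L^2(I_k)$ to $L^2(I_j)$. If $|x|\ge Nd/2$, its norm is $O(1/(Nd))$ by the last formula and Plancherel's theorem. If $|x|<Nd/2$, the phase is nonstationary and $|\mathcal K|\lesssim N^3(N^2d)^{-2}$, which gives the same bound. Thus
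\[
\|T_jT_k^*\|\lesssim\frac{\mu^{-3}}{Nd}\lesssim\frac1{N\mu\,|j-k|}.
\]
Schur's test gives $\sum_j\|T_jf\|^2\lesssim(N\mu)^{-1}(\log K)\|f\|_2^2$. We take for $Q_j$ the cube on which $\|\ei P_Nf\|_{L^2(I_j\times Q)}$ is largest and use \eqref{slot}:
\[
\|u_\mu\ei P_Nf\|_{L^2L^2}\lesssim N^{-1/2}\langle\mu\rangle^{1/4}(\log K)^{1/2}\|f\|_2 .
\]
We sum this over $\mu\ge(KN)^{-1}$. The lower frequencies contribute $O(N^{-1/2}\|f\|_2)$, because $\|u_{\le\mu}\|_\infty\lesssim\mu^{3/4}$. The resulting constant is
\[
N^{-1/2}L^{1/8}\log^{3/2}(KN)\lesssim N^{-1/2+5/32+3\beta}\le N^{-1/3}.
\]
This proves \eqref{bil1}. Summing over $N$ gives \eqref{bil2} for $M\le\nu$. For $M>\nu$ we use in addition $\|v_{\le M}-v_{\le\nu}\|_3\lesssim\nu^{-1/2}$ and $\|z\|_{L^2L^6}\lesssim\|z\|_U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{long}, assuming Proposition \ref{key}]
The quantities in \eqref{boot} are continuous in time, and the inequalities are strict at time $0$ if $\epsilon_1<\epsilon$. We show that they remain strict on $[0,T_0]$. Let $g=u_{\le\nu}$, let $N_*$ be the dyadic number in $[16L^{19/20},32L^{19/20})$, and put
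\[
x_N=\|u_N\|_{L^\infty L^2}+\|u_N\|_{L^2L^6}+\|g\,u_N\|_{L^2L^2},\qquad d_N=\|P_Nu_0\|_2+(KN)^{-2}.
\]

For $N\ge N_*$ and $h=u_{>N/16}$, we have $P_NF(u)=P_N(F(u)-F(u_{\le N/16}))$. Both $u-g$ and $u_{\le N/16}-g$ are $O(\epsilon)$ in $L^3$. So $P_NF(u)=P_NG_1+P_NG_2$, with
\[
|G_1|\lesssim|g|^2|h|,\qquad\|G_2\|_{L^2L^{6/5}}\lesssim\epsilon^2\|h\|_{L^2L^6},\qquad\|G_i\|_{L^\infty L^1}\lesssim1 .
\]
By \eqref{bil1}, $\|P_NG_1\|_*\lesssim N^{-1/3}\|gh\|_{L^2L^2}$. We estimate $\cD P_NG_1$ in $U$ by Lemma \ref{duh} with $B=(KN)^2$. For $\cD P_NG_2$, we estimate the first two norms in $x_N$ by Lemma \ref{lin} i), and the third by \eqref{bil1} and Lemma \ref{duh}. Every logarithm is thus accompanied by $N^{-1/3}$, and $N^{-1/3}\log B\le\epsilon^2$. We obtain
\begin{equation}\label{top}
x_N\lesssim d_N+\epsilon^2\sum_{N'\ge N/8}x_{N'},\qquad N\ge N_*.
\end{equation}

Let $p=20(A+3)$ and $1/4\le\sigma<1/2$. Set $w_N=(N/L)^p$ for $N\le L$, and $w_N=(N/L)^\sigma$ for $N\ge L$. The matrix $1_{N'\ge N/8}\,w_N/w_{N'}$ is bounded on $\ell^2$, uniformly in $\sigma$. By the local theory $x_N\le C(u,T_0,L)N^{-1/2}$, so $wx\in\ell^2(N\ge N_*)$. For $N_*/8\le N<N_*$, Proposition \ref{key} and \eqref{bil2} give $w_Nx_N\lesssim L^{-3}$. Therefore, if $\epsilon$ is a small absolute constant, \eqref{top} implies
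\[
\|wx\|_{\ell^2(N\ge N_*)}\lesssim\|wd\|_{\ell^2(N\ge N_*)}+L^{-3}.
\]
By \eqref{data}, $\sum_{N>L}\|P_Nu_0\|_2^2\lesssim L^{-6}$, $\sum_{N>L}N\|P_Nu_0\|_2^2\lesssim\epsilon_1^2$, and $\|P_Nu_0\|_2\lesssim L^{-2}/N$ for $N\le L$. Taking first $\sigma=1/4$ and then $\sigma\uparrow1/2$, we get
\begin{equation}\label{top2}
\|u_{>L/64}\|_{L^2L^6}\lesssim L^{-7/4},\qquad\Big(\sum_{N>L}Nx_N^2\Big)^{1/2}\lesssim\epsilon_1+L^{-1}.
\end{equation}
For $\epsilon_1\ll\epsilon$ this improves the last two bounds in \eqref{boot}. By \eqref{en} and Lemma \ref{err}, with $M=L$ and $\Psi=1$, the energy of $v$ changes by $O(L^2L^{-7/2})$. It thus stays below $10^{-4}$, which improves the first bound.

Hence \eqref{boot} and \eqref{top2} hold whenever $T_0\le K$ and $T_0<T_+$. By \eqref{basic}, $\|P_{\le1}F(u)\|_\hd\lesssim1$. So $T_+\le K$ would make $u$ bounded in $\hd$ on $[0,T_+)$, contrary to Theorem \ref{km}. Finally, $\|u_N\|_{L^8L^4}\lesssim N^{1/2}x_N$, and the $L^8L^4$ bound in \eqref{concl} follows from \eqref{top2} and the Littlewood--Paley inequality.
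\end{proof}

\section{Dispersion of the high frequencies}

Here we prove Proposition \ref{key}. We begin by writing the nonlinearity as a sum of terms that are linear in a factor of highest frequency.

\begin{lem}\label{para}
$F(v)-F(a)$ is the sum, over dyadic $1\le\eta\le2L$, of a bounded number of terms $Wz^*$. Here $z$ is $v_\eta$ or $v_{>\eta}$, and $z^*$ is $z$ or $\bar z$. For $\eta=1$ the terms are $2|a|^2v_{>1}$ and $a^2\overline{v_{>1}}$. For $\eta\ge2$, $W$ is $v_\eta v_\eta$ or $v_\eta v_{\le\eta/2}$, up to a constant and conjugation of the factors.
\end{lem}

\begin{proof}
Let $G_\eta=F(v_{\le\eta})+F'(v_{\le\eta})v_{>\eta}$. Then $G_1=F(a)+F'(a)v_{>1}$ and $G_{2L}=F(v)$. With $v'=v_{\le\eta/2}$,
\[
G_\eta-G_{\eta/2}=\big[F(v'+v_\eta)-F(v')-F'(v')v_\eta\big]+\big[F'(v'+v_\eta)-F'(v')\big]v_{>\eta}.
\]
Expand and sum over $\eta$.
\end{proof}

We call these $W$ the coefficients of order $\eta$. They have Fourier support in $|\xi|\le4\eta$, and
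\begin{equation}\label{W}
\|\nabla W\|_{3/2}\lesssim1,\qquad\|W\|_{4/3}\lesssim1\quad\text{if }\eta\ge2 .
\end{equation}

The next lemma expresses that a fast wave crosses the energy of $a$ only once.

\begin{lem}\label{tr}
There is an absolute constant $C_0\ge1$ with the following property. Let $I\subset[0,T_0]$ and $2^{10}\le M\le L$, and suppose that
\begin{equation}\label{flux}
\|u_{>M/64}\|_{L^2(I;L^6)}\le L .
\end{equation}
Let $|n|\ge C_0M$, and let $\phi\in U(I)$ have Fourier support in $|\xi_1-n|\le1$. Then
\[
\int_I\int_{\R^3}|\nabla a(t,x)|^2\,\|\phi(t,x_1,\cdot)\|^2_{L^2(\R^2)}\,dx\,dt\lesssim L^4\|\phi\|_U^2 .
\]
The same holds for the other two coordinates.
\end{lem}

\begin{proof}
It suffices to consider the class of free solutions $\phi$ with this Fourier support and $L^2$ norm at most $1$. The class is invariant under translations. Write $x=(x_1,x')$, and let
\[
\rho=\int|\phi|^2dx',\qquad j=2\im\int\bar\phi\,\partial_1\phi\,dx',\qquad\Psi(t,x_1)=\int_{x_1}^\infty\rho(t,y)\,dy .
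\]
Then $\partial_t\Psi=j$. Both $\rho$ and $\Psi$ are $O(1)$ and have Fourier support in $[-2,2]$. With $g=u_{\le M}$ and $e$ as in \eqref{en}, let $S<\infty$ be the supremum of $\int_I\int\rho e\,dx\,dt$ over the class. We have
\[
\frac d{dt}\int\Psi e=\int je+\int\rho\re(\bar g_t\partial_1g)-\int\Psi\re(\bar g_t\cR_M).
\]
Integrate over $I$, and insert $g_t=i\Delta g-iF(g)-i\cR_M$ in the middle term. The left side contributes $O(1)$. The two terms containing $\cR_M$ contribute $O(L^4)$, by Lemma \ref{err} and \eqref{flux}.

Next, $|F(g)||\nabla g|\lesssim\|g\|_\infty e\lesssim Me$. Also $|\Delta g|^2\lesssim M^2k*|\nabla g|^2$ for some $k\ge0$ with $\|k\|_1\lesssim1$. By translation invariance, the rest of the middle term is $O(MS)$. Finally $|j-2n\rho|\le\rho+\rho'$, where $\rho'$ is the density of $(\partial_1-in)\phi$, which belongs to the class. Taking the supremum, we find
\[
2|n|S\le CL^4+CMS .
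\]
So $S\lesssim L^4$ if $C_0$ is large. Since $\nabla a=P_{\le1}\nabla g$, translation invariance finishes the proof.
\end{proof}

To measure concentration at a point $(t_0,x_0)$, we move the origin of space-time to that point and use
\[
J=x+2it\nabla=\ei xe^{-it\Delta}=e^{i|x|^2/4t}\,2it\nabla\,e^{-i|x|^2/4t}.
\]
Let $\zeta_1$ be the indicator function of $\{|x|\le1\}$. For $r=2,4,8,\dots$ let $\zeta_r$ be that of $\{r/2<|x|\le r\}$. Put $Z_r=\ei\zeta_re^{-it\Delta}$.

\begin{lem}\label{wt}
Let $I=[t_0-T,t_0]\subset[0,T_0]$ and $M$ be as in Lemma \ref{tr}, and let $N\ge\max(L^{9/10},4C_0M)$. Let $m,m'$ be smooth symbols that are $O(1)$ together with their first two derivatives, supported in $N-1\le|\xi|\le16L$ and $N/12\le|\xi|\le16L$ respectively. Suppose that
\[
\phi=m(D)Z_r\phi^0,\qquad z=m'(D)Z_{r'}z^0,\qquad\|\phi^0\|_U,\ \|z^0\|_U\le1,\qquad r'\ge2r .
\]
Then, for each coefficient $W$ and the corresponding choice of $z^*$ in Lemma \ref{para},
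\[
\Big|\int_I\langle Wz^*,\phi\rangle\,dt\Big|\lesssim L^3(r/r')^{1/5}.
\]
\end{lem}

\begin{proof}
In the new coordinates $I=[-T,0]$. The operator $J$ multiplies the profile by $x$, and it does not enlarge Fourier supports. Thus $\|\phi\|_U\lesssim1$, $\|J\phi\|_U\lesssim r$ and $\|J^2\phi\|_U\lesssim r^2$, where $J^2$ denotes any $J_jJ_k$. Writing $\zeta_{r'}=\sum_jx_j\cdot x_j|x|^{-2}\zeta_{r'}$ and commuting $x_j$ with $m'(D)$, we obtain
\begin{equation}\label{zJ}
z=z_0+\sum_{j=1}^3J_jz_j,\qquad\|z_j\|_U\lesssim1/r'\quad(0\le j\le3),
\end{equation}
where the $z_j$ have Fourier support in that of $m'$. We insert \eqref{zJ} and move $J_j$ to the other factors. If $z^*=z$, this produces $\bar WJ_j\phi+2it(\partial_j\bar W)\phi$. If $z^*=\bar z$, it produces
\[
(x_j-2it\partial_j)(\bar W\phi)=\bar WJ_j\phi-2it(\partial_j\bar W)\phi-4it\bar W\partial_j\phi .
\]
By \eqref{bil2}, the terms without a factor $t$, including the one with $z_0$, contribute $O(r/r')$ on any subinterval of $I$.

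\subparagraph{Case 1:} $W=2|a|^2$. The remaining term is at most
\[
C\sum_j\|az_j\|_{L^2L^2}\,\|t\,\nabla a\,\phi\|_{L^2L^2},
\]
so it suffices to show that $\|t\,\nabla a\,\phi\|_{L^2L^2}\lesssim L^3r$. Use smooth multipliers to split $\phi$ into $O(L)$ pieces. Each piece is of the same form as $\phi$, and has Fourier support in a slab $|\xi_j-n|\le1$ with $|n|\ge N/4$. Say $j=1$. The inequality $\|f\|_\infty^2\lesssim\|f\|_2\|\nabla^2f\|_2$ on $\R^2$, applied to $e^{-i|x|^2/4t}\phi$, gives
\[
t^2|\phi(t,x)|^2\lesssim\|\phi(t,x_1,\cdot)\|_{L^2(\R^2)}\sum\|J^2\phi(t,x_1,\cdot)\|_{L^2(\R^2)}.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{tr}, each piece contributes $O(L^2r)$, as required.

\medskip
In the other cases let $\tau=r^{1/5}(r')^{4/5}$. On $|t|\le\tau$, the terms with a factor $t$ contribute $O(L\tau/r')=O(L(r/r')^{1/5})$, by \eqref{bil2} and the first bound in \eqref{W}. From now on we restrict $z$ and $\phi$ to $[-T,-\tau]$, extend them by zero, and no longer use \eqref{zJ}. The Gagliardo--Nirenberg inequality, applied to $e^{-i|x|^2/4t}f$, gives for $|t|\ge\tau$
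\begin{equation}\label{GN}
\|f\|_{12}\lesssim\tau^{-1/4}\|f\|_6^{3/4}\|Jf\|_6^{1/4},\qquad\|f\|_3\lesssim\tau^{-1/2}\|f\|_2^{1/2}\|Jf\|_2^{1/2}.
\end{equation}
Set $\delta=(r/\tau)^{1/4}=(r/r')^{1/5}$. Then $\|\phi\|_{L^2L^{12}}\lesssim\delta$.

\subparagraph{Case 2:} $\eta\ge2$. The integral is at most $\|W\|_{L^\infty L^{4/3}}\|z\|_{L^2L^6}\|\phi\|_{L^2L^{12}}\lesssim\delta$.

\subparagraph{Case 3:} $W=a^2$ and $z^*=\bar z$. We must bound $\iint\bar a^2z\phi$, and we use its oscillation in time. If $\psi\in U$ has profile $f$, let $\psi^\flat$ have profile $\int_0^1f(t+s)\,ds$, and let $\psi^\sharp=\psi-\psi^\flat$. Checking on atoms gives $\|f(\cdot+s)-f\|_{L^2L^2}\lesssim\|\psi\|_U$ for $0\le s\le1$. With $\cL=i\partial_t+\Delta$, it follows that
\[
\|\psi^\flat\|_{L^2L^6}+\|\psi^\sharp\|_{L^2L^2}+\|\cL\psi^\flat\|_{L^2L^2}\lesssim\|\psi\|_U .
\]
These operations commute with $J$ and with Fourier multipliers, and they keep the support in $t\le-\tau$. So \eqref{GN} gives
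\[
\|\phi^\flat\|_{L^2L^{12}}+\|\phi^\sharp\|_{L^2L^3}+\|\cL\phi^\flat\|_{L^2L^3}\lesssim\delta .
\]
Put $y=\Delta^{-1}z^\flat$. The norms of $y$ and $\nabla y$ in $L^2L^6$, and that of $\cL y$ in $L^2L^2$, are $O(1)$. We have the identity
\[
z\phi=z\phi^\sharp+z^\sharp\phi^\flat+\tfrac12(\cL y)\phi^\flat+\tfrac12y\cL\phi^\flat-\tfrac12\cL(y\phi^\flat)+\nabla\cdot(\phi^\flat\nabla y).
\]
Extend $a$ by $a(-T)$ for $t<-T$, and integrate against $\bar a^2$. The first four terms give $O(\delta)$ by H\"older's inequality, since $a^2$ is bounded in $L^2\cap L^{12/5}$. In the last two we integrate by parts. By \eqref{basic} and Bernstein's inequality, $\partial_t(a^2)$, $\nabla(a^2)$ and $\Delta(a^2)$ are bounded in $L^{4/3}$. Hence these terms are $O(\delta)$ as in Case 2.
\end{proof}

We now set up the induction on frequency. Let $\Lambda\ge2$ be an absolute constant, to be fixed in Step 1 below, and put
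\[
N_k=\Lambda^kL^{9/10},\qquad\lambda_k=2^{k-2}\log L\qquad(k\ge0).
\]

\begin{dfn}
A time $t\in[0,T_0]$ is $k$-good if $\|v_\eta(t)\|_3\le e^{-\lambda_j}$ for all $0\le j\le k$ and all dyadic $\eta\ge N_j$.
\end{dfn}

Every time is $0$-good, because $\|v_\eta\|_3\lesssim\eta^{-1/2}$.

Fix a smooth $\vartheta$ with $0\le\vartheta\le1$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For real $s\ge10$ let $\Pi_s$ be the multiplier with symbol $\vartheta(|\xi|-s)$. Let $\alpha=1/300$. Given $I=[t_1,t_0]\subset[0,T_0]$ and $x_0\in\R^3$, define
\[
Y(s)=\|\Pi_sv\|_{U(I)},\qquad\tilde Y(s)=\sup_rr^{-\alpha}\|Z_r\Pi_sv\|_{U(I)},
\]
where $Z_r$ is centered at $(t_0,x_0)$. Both vanish for $s\ge3L$. By \eqref{basic} and Lemma \ref{duh},
\begin{equation}\label{triv}
\tilde Y(s)\le Y(s)\lesssim L^2(1+|I|).
\end{equation}

\begin{lem}\label{rec}
Let $s\ge N\ge N_k$, let $\cB$ be the set of times in $I$ that are not $k$-good, and let $Y^*=\sup_{s'\ge N/11}Y(s')$.
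\begin{itemize}
\item[i)] $Y(s)\le C(1+L|\cB|)+(N/s)^{\lambda_k/220}\,Y^*$.
\item[ii)] If $\cB$ is empty and \eqref{flux} holds for some $2^{10}\le M\le\min(L,N/(4C_0))$, then
\[
\tilde Y(s)\le C\big(d+L\|u_{>L/64}\|_{L^2(I;L^6)}+K^{-10}\big)+(N/s)^{\lambda_k/220}\,Y^*,
\]
where $d=\sup_{s'\ge N}\sup_rr^{-\alpha}\|\zeta_r(\cdot-x_0)\,e^{i|I|\Delta}\Pi_{s'}v(t_1)\|_2$.
\end{itemize}
The constant $C$ is absolute and does not depend on $\Lambda$.
\end{lem}

\begin{proof}
We apply Lemma \ref{duh}, with $B=K$, to
\[
\Pi_sv=e^{i(t-t_1)\Delta}\Pi_sv(t_1)-i\cD\,\Pi_s\big(F(v)+\cR_L\big).
\]
By Lemma \ref{err}, $\|\cR_L\|_*\lesssim\|u_{>L/64}\|_{L^2(I;L^6)}\le L^{-1}$. Also $\|1_\cB F(v)\|_*\lesssim|\cB|$. These terms, the free term and the remainder $K^{-10}$ account for the first summand in i) or ii). Call that summand $2D$, with $C$ so large that their total is at most $D$.

On $I\setminus\cB$ we use Lemma \ref{para}, noting that $\Pi_sF(a)=0$. In a term $\Pi_s(Wz^*)$ of order $\eta$, only the frequencies of $z$ that exceed both $s-5\eta$ and $\eta/2$ contribute. So we may replace $z$ by $\Pi_{s_\eta}z$, where
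\[
s_\eta=\max(s-5\eta,\ s/11),\qquad\log(s/s_\eta)\le\min(3,\ 55\eta/s).
\]
Let $j=j(\eta)$ be the largest index $j\le k$ with $N_j\le\eta$, or $0$ if there is none. For any $z,\phi\in U$ with Fourier support in $|\xi|\ge N/12$, we claim that
\begin{equation}\label{small}
\int_{I\setminus\cB}\int|W||z||\phi|\lesssim L^{-1/4}e^{-\lambda_j}\|z\|_U\|\phi\|_U .
\end{equation}
Indeed, pair one factor of $W$ with $z$ and the other with $\phi$. If $\eta<N_0$, apply \eqref{bil2} twice and note that $e^{-\lambda_0}=L^{-1/4}$. Otherwise apply it once, and use $\|v_\eta\phi\|_2\le e^{-\lambda_j}\|\phi\|_6$ at good times.

For i), \eqref{small} yields
\begin{equation}\label{rec1}
Y(s)\le D+\sum_\eta\theta_\eta Y(s_\eta),\qquad\theta_\eta=C(\log K)L^{-1/8}e^{-\lambda_{j(\eta)}/2}.
\end{equation}

For ii), we pair $Z_r\Pi_s(Wz^*)$ with an atom $\phi^0$. This produces the test function $\phi=\chi(D/8L)\Pi_sZ_r\phi^0$. We also expand
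\[
\Pi_{s_\eta}z=\sum_{r'}m'(D)Z_{r'}\Pi_{s_\eta}v,
\]
where $m'(D)$ is $\chi(D/2L)\Pi_{s_\eta-1}$ times $P_\eta$ or $P_{>\eta}$. For $r'\le r$ we use \eqref{small}. For $r'\ge2r$ we take the geometric mean of \eqref{small} and Lemma \ref{wt}, with weights $29/30$ and $1/30$. In both cases the term with index $r'$ is at most
\[
CL^{-1/8}e^{-\lambda_j/2}\min\big(1,(r/r')^{2\alpha}\big)\,(r')^\alpha\,\tilde Y(s_\eta).
\]
The sum over $r'$ is $O(L^{-1/8}e^{-\lambda_j/2}r^\alpha\tilde Y(s_\eta))$. So \eqref{rec1} holds for $\tilde Y$ as well.

It remains to solve \eqref{rec1}. Let $p=\lambda_k/220$. If $j(\eta)=k$, then $p\log(s/s_\eta)\le3p\le\lambda_k/2$. If $j=j(\eta)<k$, then $\eta/s\le\Lambda^{j+1-k}\le2^{j+1-k}$, so $p\log(s/s_\eta)\le\lambda_j/2$. Hence
\[
\sum_\eta\theta_\eta(s/s_\eta)^p\lesssim L^{\beta-1/8}\log L,
\]
and the sum is at most $1/2$. Let $H<\infty$ be the supremum of $(s/N)^p(Y(s)-2D)_+$ over $s\ge N/11$. For $s\le N$ this expression is at most $Y^*$. For $s\ge N$ it is at most $H/2$, by \eqref{rec1}. Thus $H\le Y^*$, which is i). The same argument gives ii).
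\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $k_*$ be the least $k$ with $\lambda_k\ge\log K$, so that $2^{k_*}\le L^\beta$. Put
\[
\Lambda_1=e^{660A},\qquad\Lambda=2^{11}C_0\Lambda_1^2,\qquad\Lambda_2=11e^{1100A}.
\]
We choose $\beta\le1/300$ with $\beta\log_2(\Lambda\Lambda_2)\le1/20$. Then
\begin{equation}\label{room}
\Lambda_2^{k_*}N_{k_*}\le L^{19/20}.
\end{equation}
Let $f_0=P_{>1}v(0)$, so that $\|f_0\|_2\lesssim1$. The proof has three steps.

\begin{step}
Let $k<k_*$, $T=e^{A\lambda_k}$ and $I=[t_0-T,t_0]\subset[0,T_0]$. Suppose that all times in $I$ are $k$-good, and that
\begin{equation}\label{quiet}
\|u_{>L/64}\|_{L^2(I;L^6)}\le T^{-1},\qquad\|e^{it_0\Delta}f_0\|_\infty\le T^{-1/2}.
\end{equation}
Then $t_0$ is $(k+1)$-good.
\end{step}

Note that $L^{A/4}\le T\le K$ and $\Lambda_1^{-\lambda_k/220}=T^{-3}$, while $Y\le T^2$ by \eqref{triv}. Lemma \ref{rec} i), with $N=N_k$, gives $Y(\Lambda_1N_k)\lesssim1$. Let $M$ be the dyadic number in $[128\Lambda_1N_k,256\Lambda_1N_k)$. It is at most $L$, by \eqref{room}. Since $u=v+u_{>L}$, this bound on $Y$ and \eqref{boot} imply \eqref{flux}. So we may apply Lemma \ref{rec} ii) with $N=4C_0M$ and any $x_0$.

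To estimate $d$, we use Duhamel's formula from time $0$:
\[
e^{iT\Delta}\Pi_sv(t_0-T)=\Pi_se^{it_0\Delta}f_0-i\int_0^{t_0-T}e^{i(t_0-t)\Delta}\,\Pi_sP_{\le L}\big(F(u)-F(a)\big)\,dt .
\]
The kernel of $\Pi_s\chi(D/2L)$ has $L^1$ norm $O(L^{3/2})$, since its symbol has $H^2$ norm of that size. By \eqref{quiet}, \eqref{basic} and the dispersive estimate, the right side is $O(L^{3/2}T^{-1/2})=O(T^{-1/4})$ in $L^\infty$. The left side is $O(1)$ in $L^2$. Hence
\[
d\lesssim\sup_rr^{-\alpha}\min(1,r^{3/2}T^{-1/4})\le T^{-\alpha/6}\le e^{-50\lambda_k}.
\]
With $s=\Lambda_1N$ we get $\tilde Y(s)\lesssim e^{-50\lambda_k}$. Taking $r=1$ and $t=t_0$, we see that $\Pi_sv(t_0)$ is $O(e^{-50\lambda_k})$ in $L^2$ of every unit ball.

If $\eta\ge N_{k+1}$, then $\eta\ge2s$, so $v_\eta=P_\eta\Pi_sv$. Therefore $\|v_\eta(t_0)\|_\infty\lesssim L^{3/2}e^{-50\lambda_k}\le e^{-44\lambda_k}$. Interpolating with the $L^2$ bound gives $\|v_\eta(t_0)\|_3\le e^{-2\lambda_k}=e^{-\lambda_{k+1}}$, which proves Step 1.

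\begin{step}
For $k\le k_*$, let $n_k$ be the number of intervals $[n,n+1]$, $n\in\mathbb Z$, that contain a time in $[0,T_0]$ which is not $k$-good. Then $n_k\le e^{3A\lambda_k}$.
\end{step}

We have $n_0=0$. Assume the bound for some $k<k_*$, and let $T=e^{A\lambda_k}$. We count the unit intervals that contain a time $t_0$ to which Step 1 does not apply.

The times $t_0<T$ meet $O(T)$ of them. The times for which $[t_0-T,t_0]$ contains a time that is not $k$-good meet $O(Tn_k)$ of them. If the first bound in \eqref{quiet} fails, then $t_0$ is within distance $T+1$ of a unit interval on which $\|u_{>L/64}\|^2_{L^2L^6}\gtrsim T^{-3}$. By \eqref{boot}, these $t_0$ meet $O(T^4)$ unit intervals. Finally, Sobolev's inequality in $t$ and the Bernstein and Strichartz inequalities give
\[
\sum_n\,\sup_{t\in[n,n+1]}\|\ei f_0\|_\infty^2\lesssim\int_\R\big(\|\ei f_0\|_\infty^2+\|\ei\Delta f_0\|_\infty^2\big)\,dt\lesssim L^5 .
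\]
So the second bound in \eqref{quiet} fails somewhere in at most $O(L^5T)$ unit intervals. Altogether $n_{k+1}\le CT^4\le T^6=e^{3A\lambda_{k+1}}$.

\begin{step}
Let $I=[0,T_0]$ and $S_k=\Lambda_2^{k_*-k}N_{k_*}$. For $0\le k\le k_*$ and $s\ge S_k$ we have $Y(s)\le e^{4A\lambda_k}$.
\end{step}

We argue by downward induction. The case $k=k_*$ follows from \eqref{triv}, since $K\le e^{\lambda_{k_*}}$. Assume the claim for $k+1$. Apply Lemma \ref{rec} i) with $N=11S_{k+1}$, and use Step 2 to bound $|\cB|$. For $s\ge S_k=e^{1100A}N$ we find
\[
Y(s)\le C(1+Le^{3A\lambda_k})+e^{-5A\lambda_k}e^{8A\lambda_k}\le e^{4A\lambda_k}.
\]
This proves Step 3.

\medskip
Take $k=0$ and use \eqref{room}. We obtain $Y(s)\le L^A$ for $s=L^{19/20}$. Since $u_N=P_N\Pi_sv$ for $2s\le N\le L/2$, the proposition follows.
\end{proof}

\section{End of the proof of Theorem \ref{main} and some consequences}

Let $b=5/(2\beta)$. Since $\overline{u(-t)}$ is also a solution, it is enough to consider positive times. By \eqref{hyp}, there is a sequence of dyadic $N\to\infty$ along which $(\log N)^b\kappa_N(u_0)\to0$. For such $N$, let $L$ be dyadic with
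\[
(20\log N)^{1/\beta}\le L<2(20\log N)^{1/\beta},\qquad\text{so that}\qquad K=\exp(L^\beta)\ge N^{20}.
\]
Consider the rescaled solution $\tilde u(t,x)=\frac LN\,u\big(\frac{L^2}{N^2}t,\frac LNx\big)$. For large $N$ in the sequence,
\[
\kappa_L(\tilde u(0))=\kappa_N(u_0)\le L^{-5/2},\qquad\|P_{>L/2}\tilde u(0)\|_\hd=\|P_{>N/2}u_0\|_\hd\le\epsilon_1 .
\]
Moreover $\|P_{\le L}\tilde u(0)\|_4^2\lesssim\|u_0\|_3\|\nabla P_{\le L}\tilde u(0)\|_2\lesssim\|u_0\|_3L^{-2}$. Thus \eqref{data} holds, and Proposition \ref{long} shows that $u$ exists up to time $KL^2/N^2\ge N^{18}$. Hence $T_+=\infty$.

Now let $u_0\in L^2$. Conservation of mass and \eqref{concl} give $\|\tilde u(t)\|_{H^{1/2}}\le N$ on $[0,K]$ for large $N$. By Lemma \ref{mor} and \eqref{concl}, on this interval
\[
\|\tilde u\|^8_{L^8L^4}\lesssim\|\tilde u_{\le L}\|^4_{L^\infty L^4}\|\tilde u\|^4_{L^4L^4}+\|\tilde u_{>L}\|^8_{L^8L^4}\lesssim N^4 .
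\]
Put $\tau=N^{12}$. There is an interval $[t_0-\tau,t_0]\subset[K/2,K]$ on which $\|\tilde u\|^8_{L^8L^4}\lesssim N^{-4}$. Write
\[
e^{i(t-t_0)\Delta}\tilde u(t_0)=\ei\tilde u(0)-i\int_0^{t_0-\tau}e^{i(t-s)\Delta}F(\tilde u)\,ds-i\int_{t_0-\tau}^{t_0}e^{i(t-s)\Delta}F(\tilde u)\,ds .
\]
We estimate each term in $L^8([t_0,\infty);L^4)$.

The first has norm at most $\|\ei u_0\|_{L^8([N^{18}/2,\infty);L^4)}$, by scaling. This tends to $0$, since $\ei u_0\in L^8L^4$ by the Strichartz and Sobolev inequalities. The third tends to $0$ by Lemma \ref{lin} ii) and the choice of $t_0$. The second is a difference of two free solutions with $L^2$ norm at most $N$, so it is $O(N)$ in $L^{16/3}L^{8/3}$. Since $\|F(\tilde u)\|_1\lesssim N^3$, it is $O(N^3\tau^{-1/2})$ in $L^\infty L^\infty$ for $t\ge t_0$. By interpolation, its $L^8L^4$ norm is $O(N^{-1/3})$.

For large $N$, Lemma \ref{crit} therefore applies to $\tilde u$. This completes the proof of Theorem \ref{main}.\qed

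\medskip
Here are some consequences.

\begin{cor}
Let $0<q\le1/b$ and $u_0\in\dot B^{1/2}_{2,q}(\R^3)$, that is, $\sum_N(N^{1/2}\|P_Nu_0\|_2)^q<\infty$. Then the solution is global, and it scatters if $u_0\in L^2$.
\end{cor}

\begin{proof}
We have $\kappa_N\lesssim\sum_M\min(M/N,N/M)^{1/2}M^{1/2}\|P_Mu_0\|_2$, so $\sum_k\kappa_{2^k}^q<\infty$. Hence $\liminf_{k\to\infty}k\,\kappa_{2^k}^q=0$, which implies \eqref{hyp}.
\end{proof}

\begin{cor}
Let $u_0\in H^{1/2}(\R^3)$. The solution is global and scatters if either
\begin{itemize}
\item[i)] $\log^b(2+|\xi|)\,|\xi|^{1/2}\hat u_0\in L^2$, or
\item[ii)] $\hat u_0$ vanishes on $N(\log N)^{-3b}\le|\xi|\le N(\log N)^{3b}$ for infinitely many dyadic $N\ge4$.
\end{itemize}
\end{cor}

\begin{proof}
In case i), $\sum_{N\ge2}(\log N)^{2b}\kappa_N^2<\infty$. In case ii), $\kappa_N\lesssim(\log N)^{-3b/2}\|u_0\|_\hd$ for those $N$.
\end{proof}

\begin{cor}
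If $u_0\in\hd$ and $T_+<\infty$, then there is $c>0$ such that $\kappa_N(u_0)\ge c(\log N)^{-b}$ for every large dyadic $N$.
\end{cor}

This restates the first part of Theorem \ref{main}.

\begin{rem}
Every $u_0\in\hd$ satisfies \eqref{hyp} with $b=1/2$, because $\sum\kappa_N^2<\infty$. So Theorem \ref{main} with that exponent would give global existence for all data in $\hd$, and scattering for all data in $H^{1/2}$. The argument above does not reach it. It would require essentially exponential decay in frequency, as obtained for radial solutions in \cite{CSSWZ}. Step 1 of Section 4 yields only a stretched exponential, since it multiplies the frequency by $\Lambda$ in order to double $\lambda_k$.
\end{rem}

\begin{thebibliography}{CSSWZ}

\bibitem[B]{B} J. Bourgain, \emph{Scattering in the energy space and below for 3D NLS}, J. Anal. Math. 75 (1998), 267--297.

\bibitem[CW]{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. 14 (1990), 807--836.

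\bibitem[CSSWZ]{CSSWZ} M. Chen, J. Shen, Q. Su, Y. Wu and Z. Zhao, \emph{Scattering for the radial defocusing cubic Schr\"odinger equation in $\dot H^{1/2}(\R^3)$}, arXiv:2612.50887.

\bibitem[CKSTT]{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004), 987--1014.

\bibitem[D1]{D1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, cubic nonlinear Schr\"odinger equation when $n=3$ via a linear-nonlinear decomposition}, Discrete Contin. Dyn. Syst. 33 (2013).

\bibitem[D2]{D2} B. Dodson, \emph{Global well-posedness and scattering for nonlinear Schr\"odinger equations with algebraic nonlinearity when $d=2,3$ and $u_0$ is radial}, Camb. J. Math. 7 (2019).

\bibitem[D3]{D3} B. Dodson, \emph{Global well-posedness for the defocusing, cubic nonlinear Schr\"odinger equation with initial data in a critical space}, arXiv:2004.09618.

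\bibitem[DM]{DM} B. Dodson and J. Murphy, \emph{A new proof of scattering below the ground state for the non-radial focusing NLS}, arXiv:1712.09962.

\bibitem[KT]{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem[KM]{KM} C. Kenig and F. Merle, \emph{Scattering for $\dot H^{1/2}$ bounded solutions to the cubic, defocusing NLS in 3 dimensions}, Trans. Amer. Math. Soc. 362 (2010), 1937--1962.

\bibitem[KPV]{KPV} C. Kenig, G. Ponce and L. Vega, \emph{Small solutions to nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 255--288.

\bibitem[KoT]{KoT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005), 217--284.

\bibitem[PV]{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

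\bibitem[SW]{SW} J. Shen and Y. Wu, \emph{Global well-posedness and scattering of 3D defocusing, cubic Schr\"odinger equation}, Math. Res. Lett.

\bibitem[Su]{Su} Q. Su, \emph{Global well-posedness and scattering for defocusing, cubic NLS in $\R^3$}, arXiv:1111.4021.

\bibitem[SZ]{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>1/2$}, arXiv:2609.24830.

\end{thebibliography}

\end{document}
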